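# Planar Shortest Paths and Edit Distance in Polynomial Time and $n^{\varepsilon}$ Catalytic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, we compute exact shortest paths in directed planar graphs in deterministic polynomial time, using $O(\log n)$ bits of ordinary memory and $O(n^\varepsilon)$ bits of catalytic memory. Arc lengths are polynomially bounded integers and may be negative. The same bounds follow for planar reachability, planar bipartite perfect matching, edit distance, and longest common and increasing subsequences. These bounds are new even if all the memory is ordinary. In polynomial time, the best previous space bounds were $\tilde O(\sqrt n)$ for planar reachability and $n/2^{\Theta(\sqrt{\log n})}$ for edit distance.

## 1. Introduction

How little memory suffices to find a path in polynomial time? For general digraphs the best known bound is $n/2^{\Theta(\sqrt{\log n})}$, due to Barnes, Buss, Ruzzo and Schieber [3]. For planar digraphs, Imai et al. [13] obtained $O(n^{1/2+\varepsilon})$ in 2013, and the exponent $1/2$ has stood since. For exact edit distance, even $O(n^{0.99})$ was open. Chmel et al. [8] write that improvements for edit distance and longest common subsequence (LCS) beyond the general reachability bound "seem firmly out of reach".

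We obtain space $O(n^\varepsilon)$ for all of these planar and string problems, and nearly all of that space can be catalytic. A *catalytic machine* [4] has a read-only input, a write-only output, a work tape, and a catalytic tape. The catalytic tape starts with arbitrary contents, which must be restored at the end.

The best previous polynomial-time bounds known to us are as follows.

| Problem | Ordinary space | Catalytic space, with $O(\log n)$ work space |
|---|---|---|
| Planar reachability | $\tilde O(\sqrt n)$ [2] | $n/2^{\Theta(\sqrt{\log n})}$ [8] |
| Planar shortest paths | $O(n^{1/2+\varepsilon})$ [5] | $n/2^{\Theta(\sqrt{\log n})}$ [7] |
| Planar bipartite perfect matching | $O(n^{1/2+\varepsilon})$ [5] | $n/2^{\Theta(\sqrt{\log n})}$ [7] |
| Edit distance, LCS | $n/2^{\Theta(\sqrt{\log n})}$ [16] | $n/2^{\Theta(\sqrt{\log n})}$ [8] |
| Longest increasing subsequence | $\sqrt n/2^{\Omega(\sqrt{\log n})}$ [18] | as for LCS |

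For reachability alone, better ordinary-space bounds were known in special planar graphs: $O(n^{1/4+\varepsilon})$ in grid graphs [14] and $O(n^\varepsilon)$ in layered planar graphs [6].

### Results

**Theorem 1.** For every $\varepsilon>0$ there is a deterministic catalytic algorithm for the following task that uses polynomial time, $O(\log n)$ work space and $O(n^\varepsilon)$ catalytic space. The input is an $n$-vertex planar digraph with polynomially bounded integer arc lengths. The algorithm reports whether there is a negative cycle. If there is none, it outputs for every pair $s,v$ a shortest $s$–$v$ path, or reports that no path exists.

The same holds for digraphs of any fixed Euler genus. No embedding needs to be given.

**Corollary 2.** The same bounds hold for:

1. edit distance, LCS, longest increasing subsequence, and dynamic time warping with polynomially bounded integer costs, including the output of an optimal solution;
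2. perfect matching in planar bipartite graphs, and maximum $s$–$t$ flow in planar digraphs with polynomially bounded integer capacities.

A blank tape can serve as the catalytic tape. Hence **all these problems can be solved in polynomial time and $O(n^\varepsilon)$ ordinary space.**

The exponent of the running time grows rapidly with $1/\varepsilon$. We do not obtain polylogarithmic space, and we do not improve the bound for general digraphs.

### Approach and credit

Our proof of Lemma 3 uses the key idea of Kaplan, Kaplan and Kaplan [15]. A machine that cannot store a vector can still evaluate a polynomial of it, provided the vector can be replayed as a stream. The machine adds the stream repeatedly to catalytic registers and takes a finite difference, which cancels their unknown contents.

We apply this idea to streams that are generated on demand, namely the arcs of small auxiliary graphs. Iterating the second difference decides reachability in such a graph without storing it (Lemma 3). That reachability is catalytically computable is already known [4, 9].

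These computations can be nested a constant number of times within our bounds. Our main contribution is therefore a reduction from planar shortest paths to a *constant number of rounds* of reachability queries on general digraphs with $n^{\delta}$ vertices, for any $\delta>0$. It has two parts.

- Section 3 gives such a reduction for acyclic graphs covered by a few long chains.
- Section 5 uses it to improve a spanning tree. The current tree supplies the separator used to compute the next tree, and each round shrinks the error by a polynomial factor.

We also use several classical ideas. Separators made of tree paths come from Lipton and Tarjan [17], and Thorup [21] used them for directed reachability and distances. Recording only the extreme reachable vertex of a path appears in [21, 6]. Our repeated reduction of an additive error is a form of scaling [11].

## 2. Finite differences and pipelines

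Throughout, every vertex reaches itself.

**Lemma 3.** Reachability in an $N$-vertex digraph can be decided in time $N^{O(1)}$ with $O(\log N)$ work space and $O(N^3\log^2N)$ catalytic space.

*Proof.* Let $A_0$ be the adjacency matrix with ones on the diagonal. Put $A_{t+1}=2A_t^2$ and $h=\lceil\log_2N\rceil$. Then $u$ reaches $v$ if and only if $A_h[u,v]\ne0$.

If $\alpha_t$ is the largest entry of $A_t$, then $2N\alpha_{t+1}\le(2N\alpha_t)^2$. So $\alpha_h<(2N)^{2N}\le 2^B$, where $B=2N\lceil\log_2 2N\rceil$.

View the catalytic tape as $N\times N$ matrices $R_0,\dots,R_h$ over $\mathbb Z/2^B\mathbb Z$. For $\gamma\in\{1,-1,-2\}$ we define a procedure $\mathrm{Pass}_t(\gamma)$ whose only net effect is to add $\gamma A_t$ to $R_t$. For $t=0$ it scans the arcs and the diagonal. The procedure $\mathrm{Pass}_{t+1}(\gamma)$ is the three-pass algorithm of [15, §3.1], with $\mathrm{Pass}_t$ supplying the stream:

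1. Add $\gamma R_t^2$ to $R_{t+1}$, then run $\mathrm{Pass}_t(1)$.
2. Add $-2\gamma R_t^2$ to $R_{t+1}$, then run $\mathrm{Pass}_t(1)$.
3. Add $\gamma R_t^2$ to $R_{t+1}$, then run $\mathrm{Pass}_t(-2)$.

If $R_t$ initially holds $\tau$, then it is restored, and $R_{t+1}$ increases by
$$\gamma\left(\tau^2-2(\tau+A_t)^2+(\tau+2A_t)^2\right)=2\gamma A_t^2=\gamma A_{t+1}.$$
This identity does not require commutativity.

We can add $\pm2^i$ to a register in place with $O(\log B)$ work bits. By looping over pairs of bits, we can therefore add a constant multiple of a product of two registers to a third. The recursion stack needs $O(1)$ bits per level, and there are $O(3^h)$ calls.

Finally, for each bit of $R_h[u,v]$ in turn, remember that bit, run $\mathrm{Pass}_h(1)$, compare, and run $\mathrm{Pass}_h(-1)$. Some bit changes if and only if $A_h[u,v]\neq0$. ∎

A **pipeline** is a fixed finite sequence of stages, each mapping a string to a string. There are two kinds of stage:

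- A *logspace stage* is a deterministic logspace transducer.
- A *closure stage* receives a list of digraphs together with other data, and appends the reachability relation of each listed digraph.

The number of stages is independent of the input, so all intermediate strings have polynomial length. The **width** of a pipeline on an input is the largest number of vertices in a digraph listed for a closure stage.

Pipelines can be concatenated. A pipeline can also be applied to every item of a list while other data is retained: at each stage, process the items one after another. Neither operation increases the width.

**Lemma 4.** Fix a pipeline and a logspace-computable bound $N\le n^{O(1)}$. On length-$n$ inputs on which its width is at most $N$, its output can be computed in polynomial time with $O(\log n)$ work space and $O(N^3\log^2N)$ catalytic space. On all other inputs, the machine still halts within these bounds and restores its tape.

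*Proof.* Give each stage its own work area and its own catalytic block. To compute an output bit of a logspace stage, run it and count output positions. To compute a reachability bit of a closure stage, use Lemma 3, answering $0$ if the digraph is too large. Whenever a stage needs an input bit, compute that bit recursively from the preceding stage.

Each call restores its block, and at most one call per stage is active at a time. Each call takes polynomially many steps and makes polynomially many subcalls. The depth is constant. ∎

We use two published results: undirected connectivity is in logspace [20], and so are planarity testing and the construction of a planar embedding [1, 20]. The first also gives logspace algorithms for connected components, spanning trees, tree paths, ancestor tests and subtree sums.

## 3. Reachability in graphs with few chains

An **$(a,w)$-chain graph** is a digraph given with a partition of its vertices into linearly ordered *chains* $C_1,\dots,C_a$. Each chain has at most $w$ vertices and may be empty. We require that:

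- the arcs inside a chain are exactly the pairs $x\to x'$ with $x$ before $x'$;
- every other arc goes from some $C_i$ to some $C_j$ with $i<j$.

Chain graphs are acyclic, and their induced subgraphs are chain graphs. In the next lemma, the width does not depend on the length of the chains.

**Lemma 5.** For every fixed integer $t\geq 0$ there is a pipeline that, for any $a\ge2$, computes the reachability relation of an $(a,a^t)$-chain graph with width at most $a^7$.

*Proof.* We use induction on $t$. If $t\le6$, one closure stage suffices. Let $t>6$, and call the graph $D$.

First add the arc $x\to y$ whenever $x$ precedes some $x'$ in its chain with $x'\to y$. This preserves reachability and the chain graph conditions. It also ensures:

> **(M)** If $x$ precedes $x'$ in a chain and $x'\to y$, then $x\to y$.

**Rounding.** Cut each chain into consecutive *buckets* of $a^{t-6}$ vertices, the last possibly smaller. Number the buckets of each chain $1,2,\dots$. There are at most $b=a^6$ of them per chain. Let $\beta(x)$ be the number of the bucket containing $x$.

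Form a digraph on the buckets, with an arc $B\to B'$ if the last vertex of $B$ has an arc into $B'$. It has at most $a^7$ vertices, so one closure stage gives its reachability relation. If $B$ reaches $B'$ in this digraph, then in $D$ every vertex of $B$ reaches the last vertex of $B'$.

Let $\rho_j(B)$ be the least number of a bucket of $C_j$ reachable from $B$, or $b+1$ if there is none. Write $\rho_j(x)=\rho_j(B)$ for $x\in B$. Then:

- **(i)** $\rho_j$ is nondecreasing along each chain, since a bucket has arcs to all later buckets of its chain.
- **(ii)** If $x\in C_j$, then $\rho_j(x)\le\beta(x)$.
- **(iii)** If $y$ is the earliest vertex of $C_j$ reachable from $x$ in $D$, then $\beta(y)\le\rho_j(x)$.

**Special buckets.** Call a bucket $B$ *special* if it is first in its chain, or if $\rho_j(B)-\rho_j(B^-)>a^3$ for some $j$, where $B^-$ is the preceding bucket. A vertex is special if its bucket is.

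By (i), each $j$ accounts for at most $b/a^3=a^3$ such jumps on any one chain. So each chain has at most $a^4+1\le a^5$ special buckets. We also have:

- **(iv)** If $x$ is not special and $x\to y$, then $\rho_j(y)\ge\rho_j(x)-a^3$ for every $j$.

Indeed, let $x\in B$. By (M), the last vertex of $B^-$ has an arc to $y$. Hence $\rho_j(y)\ge\rho_j(B^-)\ge\rho_j(B)-a^3$.

**First recursive call.** For each vertex $x$, define its *window*
$$W(x)=\bigcup_j\{y\in C_j:\ \rho_j(x)-a^4\le\beta(y)\le\rho_j(x)\}.$$
It contains at most $a^4+1\le a^5$ buckets of each chain. So $D[W(x)]$ is an $(a,a^{t-1})$-chain graph. Apply the inductive pipeline to the list of all these graphs.

Write $x\Rightarrow y$ if $x=y$, or $x\to y$, or there are arcs $x\to x'$ and $y'\to y$ such that $D[W(x')]$ contains a path from $x'$ to $y'$. This relation can now be computed in logspace, and it implies reachability in $D$.

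**Second recursive call.** Let $D'$ be the digraph on the special vertices whose arcs are the pairs $x\Rightarrow y$ with $x\ne y$. It is an $(a,a^{t-1})$-chain graph. Compute its reachability relation by induction.

**Output.** Declare that $x$ reaches $y$ if some $y^*$, equal to $y$ or before it in its chain, satisfies one of the following:

- $x\Rightarrow y^*$;
- there are special vertices $u,u'$ such that $x\Rightarrow u$, $u$ reaches $u'$ in $D'$, and $u'\Rightarrow y^*$.

Every declared pair is a reachable pair. It remains to prove the converse.

Call a path *tight* if each of its vertices is the earliest vertex of its chain that is reachable from the path's first vertex. A tight path has at most $a$ vertices, and its subpaths are tight.

Fix $x$, and let $m_j$ be the earliest vertex of $C_j$ reachable from $x$, when one exists. We show by induction on $j$ that there is a tight path from $x$ to $m_j$. This is trivial if $m_j=x$. Otherwise $m_j$ has an in-neighbour reachable from $x$. By minimality of $m_j$, this in-neighbour lies in some $C_i$ with $i<j$. By (M), $m_i\to m_j$, and we append this arc to a tight path to $m_i$.

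Next, let $x_0,\dots,x_r$ be a tight path with no special internal vertex. We claim that $x_0\Rightarrow x_r$. This is immediate if $r\le1$. Otherwise let $1\le l\le r-1$, and suppose $x_l\in C_j$. By (iv), (ii) and (iii), in that order,
$$\rho_j(x_1)-a^4\ \le\ \rho_j(x_l)\ \le\ \beta(x_l)\ \le\ \rho_j(x_1).$$
So $x_1,\dots,x_{r-1}$ all lie in $W(x_1)$, which proves the claim.

Finally, suppose $x$ reaches $y\in C_j$. Take $y^*=m_j$ and cut a tight path from $x$ to $y^*$ at its special internal vertices. By the claim, the endpoints of each piece are related by $\Rightarrow$. So the pair $(x,y)$ is declared. ∎

## 4. Separators from an arbitrary spanning tree

A *root path* of a rooted tree is the path from the root to some vertex. The next lemma is a logspace form of the standard tree-path separator. The partition of the dual tree follows the critical-vertex method of [12].

**Lemma 6.** Given a connected simple planar graph $H$ with $m$ vertices, a rooted spanning tree $T$, and $k\ge1$, one can find in logspace between $1$ and $6k$ root paths whose union $Z$ has the following property: every component of $H-Z$ has at most $m/k$ vertices.

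*Proof.* If $m\le2$, take all root paths. Otherwise embed $H$, put a new vertex in every face, and join it to every corner of that face. The result is a plane multigraph whose faces are triangles. Extend $T$ to a spanning tree $T^+$ by attaching each new vertex as a leaf.

By planar duality, the duals of the edges outside $T^+$ form a spanning tree $T^*$ on the triangles. For such an edge $e$, its fundamental cycle in $T^+$ separates the triangles of one component of $T^*-e^*$ from those of the other.

Root $T^*$, and charge each vertex of $H$ to one incident triangle. Let $\omega(f)$ be the total charge in the subtree of $f$, and put $q(f)=\lfloor k\omega(f)/m\rfloor$. Call $f$ *critical* if $q(f)\ge1$ and $q(f)>q(f')$ for every child $f'$. All of this is computable in logspace.

If $q(f)=0$, the subtree of $f$ has no critical triangle. If $q(f)\ge1$, it has at most $2q(f)-1$. This follows by induction, using that the children's $q$-values sum to at most $q(f)$:

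- If no child has positive $q$-value, the count is $1$.
- If exactly one child $f'$ does, the count is at most $2q(f')-1$, plus one only when $q(f)>q(f')$.
- If at least two do, the count is at most $(2q(f)-2)+1$.

The root has $q$-value $k$, so there are between $1$ and $2k-1$ critical triangles.

Delete the critical triangles from $T^*$, and call the remaining components *pieces*. Each piece has charge less than $m/k$. To see this, let $f$ be its top triangle. The claim is immediate if $q(f)=0$. Otherwise descend through children of equal $q$-value until reaching a critical triangle $f'$. The piece avoids the subtree of $f'$, so its charge is at most $\omega(f)-\omega(f')<m/k$.

Let $Z^+$ be the union of the root paths in $T^+$ to the corners of the critical triangles. Then $Z=Z^+\cap V(H)$ is a union of at most $6k$ root paths of $T$.

Let $v\in V(H)\setminus Z$. No triangle incident with $v$ is critical. Suppose two of these triangles lay in different pieces. The $T^*$-path between them would then contain the dual of an edge of a critical triangle. The fundamental cycle of that edge lies in $Z^+$ and separates the two triangles, so it would contain $v$. This is a contradiction.

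Thus all triangles incident with $v$ lie in one piece. Adjacent vertices share a triangle, so each component of $H-Z$ is charged entirely to one piece. ∎

## 5. Shortest paths in a constant number of stages

A **network** is a connected simple planar graph in which each edge $uv$ carries two arcs, with integer lengths $\operatorname{len}(u,v)$ and $\operatorname{len}(v,u)$, and no closed walk has negative length. Connected induced subgraphs of networks are networks.

An **$L$-exact table** gives, for each ordered pair $(s,v)$, a simple $s$–$v$ path. This path must be shortest whenever some shortest $s$–$v$ walk has at most $L$ arcs.

**Proposition 7.** Fix an integer $c\geq 1$. For all $0\le i,j\le c$ there is a pipeline $P_{i,j}$ with the following behaviour. Its input is an integer $k\ge2$ in unary and a network $G$ with $m\le k^j$ vertices and lengths in $[-W,W]$, where $2mW<k^c$. It outputs a $k^i$-exact table, and its width is at most $(36k^4)^7$.

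*Proof.* We use induction on $i+j$. If $j=0$, there is only one vertex. If $i=0$, output the empty path when $s=v$, the arc when $s$ and $v$ are adjacent, and a path in a spanning tree otherwise.

Now let $i,j\ge1$. First run $P_{i-1,j}$ on $G$. We describe the rest for one source $s$; the pipeline is applied to the list of all sources.

Let $d(v)$ be the distance from $s$ to $v$. Call $v$ *good* if some shortest $s$–$v$ walk has at most $k^i$ arcs. For a spanning tree $T$ rooted at $s$, let $\ell(v)$ be the length of the tree path from $s$ to $v$. Its *excess* is
$$e(v)=\ell(v)-d(v)\ge0.$$
We say that $T$ has *error below $\eta$* if $e(v)<\eta$ for every good $v$. Distances, goodness and excess are used only in the analysis.

Every spanning tree has error below $k^c$, since $2mW<k^c$. We give a pipeline that turns a tree with error below $\eta$ into one with error below $\eta/k$. Apply it for $\eta=k^c,k^{c-1},\dots,k$. The final tree has error below $1$. Lengths are integers, so its paths to good vertices are shortest, as required.

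**Step 1: separate and recurse.** Apply Lemma 6 to $G$ and $T$, obtaining a set $Z$ that contains $s$. Assign each vertex of $Z$ to the first root path containing it. This partitions $Z$ into at most $6k$ downward paths $Q_1,Q_2,\dots$ of $T$.

Each component of $G-Z$ has at most $k^{j-1}$ vertices. Run $P_{i,j-1}$ on the list of these components.

A *link* is a walk of one of the following two types, starting at some $z\in Z$:

- **(a)** the path from $z$ to any vertex in the table computed by $P_{i-1,j}$;
- **(b)** an arc from $z$ into a component $C$ of $G-Z$, followed by a path from the table of $C$, optionally followed by an arc into $Z$.

Let $\lambda(z,v)$ be the least length of a link from $z$ to $v$. It is finite because of type (a). Given the tables, $\lambda(z,v)$ and a link attaining it can be computed in logspace.

**Claim.** For every good $v$ there are good vertices $z_0=s,z_1,\dots,z_r\in Z$, with $r<2k$, such that, putting $z_{r+1}=v$,
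$$d(z_{t+1})=d(z_t)+\lambda(z_t,z_{t+1})\qquad(0\le t\le r).\tag{1}$$

*Proof of the claim.* Take a shortest $s$–$v$ walk with at most $k^i$ arcs. Cut it into at most $k$ blocks of at most $k^{i-1}$ arcs each, with consecutive blocks sharing an endpoint. In each block that meets $Z$, mark the first and last positions that lie in $Z$.

Let $z_0,\dots,z_r$ be the vertices at the marked positions, in order. Then $z_0=s$ and $r<2k$. Each $z_t$ is good, because prefixes of shortest walks are shortest.

Consider the portion of the walk from $z_t$ to $z_{t+1}$. It is a shortest walk, so no link between its endpoints is shorter. It remains to find a link of equal length. If the portion lies within one block, the link of type (a) has equal length.

Otherwise the portion has at least two arcs, and none of its internal positions lies in $Z$. Indeed, such a position would be unmarked. It would therefore lie between two marks of a single block, and that block would contain the whole portion.

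So the positions of the portion outside $Z$ form a nonempty subwalk inside one component $C$. This subwalk is shortest in $G$, hence in $C$, and has at most $k^i$ arcs. The table of $C$ contains a path of the same length between its endpoints. This gives the required link of type (b). ∎

**Step 2: build a chain graph.** Put $\Delta=\eta/(2k^2)$. Define a digraph $D$ whose vertices are the triples $(t,p,z)$, where $z\in Z$ and $t,p$ are integers with
$$0\le t<2k,\qquad -2k\le p<2k^2.$$
Give each vertex the value
$$\operatorname{val}(t,p,z)=\ell(z)-p\Delta.$$
There are two kinds of arc:

- *Chain arcs* $(t,p,z)\to(t,p,z')$, whenever $z$ precedes $z'$ on one of the paths $Q_l$.
- *Link arcs* $(t,p,z)\to(t+1,p',z')$, whenever
$$\operatorname{val}(t,p,z)+\lambda(z,z')\le\operatorname{val}(t+1,p',z').$$

After clearing the denominator $2k^2$, these tests involve only $O(\log k)$-bit integers. So $D$ can be built in logspace.

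There is one chain for each choice of $t$, $p$ and $Q_l$. The number of chains is at most
$$2k\cdot(2k^2+2k)\cdot6k\le36k^4=:a.$$
Each has at most $m\le a^c$ vertices. With the chains listed in order of nondecreasing $t$, the digraph $D$ is an $(a,a^c)$-chain graph. Compute its reachability relation by Lemma 5, with width at most $a^7$.

**Step 3: extract better walks.** Let $o=(0,0,s)$, which has value $0$. Each arc of $D$ represents a walk in $G$ whose length is at most the increase in value along the arc. For a link arc this holds by definition. For a chain arc, the downward tree path has length exactly $\ell(z')-\ell(z)$. Hence a path in $D$ from $o$ to $(t,p,z)$ expands to an $s$–$z$ walk of length at most $\operatorname{val}(t,p,z)$.

For each vertex $v$ of $G$, choose a vertex $x=(t,p,z)$ reachable from $o$ that minimizes $\operatorname{val}(x)+\lambda(z,v)$. Find a path from $o$ to $x$ by repeatedly moving to the first out-neighbour that reaches $x$. This terminates because $D$ is acyclic, and it takes logspace given the reachability relation. Expand the path and append a best link from $z$ to $v$. Call the resulting walk $\Gamma_v$.

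We show that
$$\operatorname{len}(\Gamma_v)<d(v)+\eta/k\qquad\text{for every good }v.\tag{2}$$
Take $z_0,\dots,z_r$ from the claim, and put
$$p_t=\lfloor e(z_t)/\Delta\rfloor-t.$$
Since $z_t$ is good, $0\le e(z_t)<\eta=2k^2\Delta$. So $x_t=(t,p_t,z_t)$ is a vertex of $D$. Also $x_0=o$, because $e(s)=0$. By the definition of $p_t$,
$$\operatorname{val}(x_t)=d(z_t)+\sigma_t,\qquad\text{where }\ t\Delta\le\sigma_t<(t+1)\Delta.$$
The numbers $\sigma_t$ increase with $t$. By (1), each $x_t\to x_{t+1}$ with $t<r$ is therefore a link arc. Thus $x_r$ is reachable from $o$, and
$$\operatorname{val}(x_r)+\lambda(z_r,v)=d(v)+\sigma_r<d(v)+2k\Delta=d(v)+\eta/k.$$
This proves (2).

**Step 4: turn the walks into a tree.** For each vertex $u$, consider all prefixes ending at $u$ of all the walks $\Gamma_v$. Choose one that lexicographically minimizes the pair (length, number of arcs), and call this pair $\mu(u)=(\mu_1(u),\mu_2(u))$. There are no negative closed walks, so $\mu(s)=(0,0)$.

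For $u\ne s$, let $\pi(u)$ be the vertex before $u$ on the chosen prefix. This is computable in logspace. Removing the last arc of that prefix shows that
$$\mu(\pi(u))+\bigl(\operatorname{len}(\pi(u),u),\,1\bigr)\ \le_{\mathrm{lex}}\ \mu(u).\tag{3}$$
If the pointers $\pi$ contained a cycle, summing (3) around it would give a nonempty closed walk with (length, number of arcs) $\le_{\mathrm{lex}}(0,0)$. This is impossible. So the pointers define a spanning tree $T'$ rooted at $s$.

By (3) and induction on depth, the path to $u$ in $T'$ has length at most $\mu_1(u)\le\operatorname{len}(\Gamma_u)$. By (2), $T'$ has error below $\eta/k$.

**Number of stages.** The pipeline $P_{i,j}$ consists of one copy of $P_{i-1,j}$, $c$ copies of $P_{i,j-1}$, $c$ copies of the pipeline of Lemma 5, and $O(c)$ further logspace stages. Its number of stages therefore depends only on $c$, $i$ and $j$. Every closure stage comes from Lemma 5 with $a=36k^4$, which gives the stated width. ∎

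## 6. Proofs of the main results

### Proof of Theorem 1

Treat each weakly connected component separately. A negative loop is a negative cycle. Discard all other loops, and keep only the shortest among parallel arcs.

Let $U\ge1$ bound the absolute values of the lengths. Add every missing reverse arc with length $W=2nU$. This does not change the underlying undirected graph.

A simple cycle containing a new arc has positive length, so no negative cycle is created. A simple path containing a new arc has length greater than $nU$, while every other simple path has length less than $nU$. Hence, when there is no negative cycle, the result is a network whose shortest paths give both reachability and shortest paths in the input.

For a constant $c$, put $k=\lceil(2nW+1)^{1/c}\rceil$ and run $P_{c,c}$. Every pair has a shortest path with fewer than $n\le k^c$ arcs, so all paths in the table are shortest.

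The width is $N=O(k^{28})$. By Lemma 4, the computation uses polynomial time, $O(\log n)$ work space, and $O(N^3\log^2N)=O(k^{85})$ catalytic space. Since $W\le n^{O(1)}$, this is $O(n^\varepsilon)$ for a sufficiently large constant $c$.

**Negative cycles.** Run the same computation with the time and space bounds of all logspace stages enforced, so that it halts on every input. In each component, fix a source. Check that the output assigns to the vertices numbers $\tilde d(v)$ satisfying
$$\tilde d(v)\le\tilde d(u)+\operatorname{len}(u,v)$$
on every arc. If there is no negative cycle, the computed distances pass this check. If there is one, no numbers can pass it. The catalytic tape is restored in both cases.

**Fixed genus.** Planarity was used only in Lemma 6. We show that the lemma holds for Euler genus at most $g$, with $6k+2g$ root paths. This changes only the constant $36$ in Proposition 7.

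Embed $H$ cellularly in a surface of Euler genus at most $g$. By the tree–cotree decomposition [10], for any spanning tree $T$ there is a set $F$ of at most $g$ edges such that the complement of $T\cup F$ in the surface is an open disc.

Let $Z_0$ be the subtree formed by the root and the root paths to the endpoints of $F$. Pruning the other branches of $T$ keeps the complement an open disc. So collapsing $Z_0\cup F$ to a point produces a sphere, and the contracted graph $H/Z_0$ is planar.

Since $g$ is fixed, we can try all sets of at most $2g$ endpoints in logspace until we find one whose contraction is planar. Apply Lemma 6 to $H/Z_0$ and $T/Z_0$, after removing loops and parallel edges. Then add the root paths forming $Z_0$. ∎

### Proof of Corollary 2

Each reduction below is in logspace, so it can be added to the pipeline. A polynomial increase in size is absorbed by choosing a smaller $\varepsilon$.

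**Sequences.** The usual alignment graph has vertices $(x,y)$, with arcs to $(x+1,y)$, $(x,y+1)$ and $(x+1,y+1)$. It has one diagonal per grid cell and is therefore planar. Each problem is a corner-to-corner shortest path problem in this graph.

- For edit distance, horizontal and vertical arcs have length $1$. A diagonal has length $0$ for a match and $1$ for a mismatch.
- For LCS, matching diagonals have length $-1$ and all other arcs have length $0$.
- For dynamic time warping, each arc has the cost of the pair at its head, and the cost of the initial pair is added at the end.

A longest increasing subsequence is an LCS of the input and the sorted list of its distinct values. That list is computable in logspace.

**Flows and matchings.** We use the reduction of Miller and Naor [19]. Suppose we want an integer flow with $0\le x_e\le u_e$ and prescribed net outflows, in a connected plane digraph. The outflows must sum to zero. If they do, subtree sums in a spanning tree give an integer vector $x^0$ with these outflows, ignoring the bounds.

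Every other such vector differs from $x^0$ by an integer circulation. These circulations are exactly the vectors $\phi(L_e)-\phi(R_e)$, where $\phi$ is an integer function on the faces and $L_e,R_e$ are the faces to the left and right of $e$. The bounds become
$$\phi(R_e)\le\phi(L_e)+x^0_e,\qquad \phi(L_e)\le\phi(R_e)+u_e-x^0_e.$$

These are difference constraints on the planar dual. They are solvable exactly when the corresponding weighted digraph has no negative cycle. In that case the distances from any face are a solution, and Theorem 1 computes them.

For bipartite perfect matching, direct all edges from one side to the other, use unit capacities, and prescribe outflow $1$ on the first side and $-1$ on the second. For maximum flow, try each of the polynomially many flow values. ∎
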